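\documentclass[12pt]{article}

\title{Counting ramified coverings and the cohomology
of Hurwitz spaces \\
{\Large (Betti numbers and the degree \\
of the Lyashko--Looijenga map)}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb}
\usepackage{theorem}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\K{{\mathbb K}}
\def\CP{{\mathbb C}{\rm P}}
\def\cH{{\cal H}}
\def\cM{{\cal M}}
\def\Aut{{\rm Aut}}
\def\Br{{\rm Br}}
\def\Conf{{\rm Conf}}
\def\Tor{{\rm Tor}}
\def\qed{{\hfill $\diamond$}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
{\theorembodyfont{\rmfamily}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}
}

\begin{document}

\maketitle

\begin{abstract}
An open stratum of a Hurwitz space covers the space of configurations of $b$ points in the plane, and the degree $\mu$ of this covering is a Hurwitz number. We prove that the Betti numbers of the stratum, over any field, add up to at most $\beta(b)\,\mu$, where $\beta(b)$ is the number of partitions of $b$ into powers of~$2$. This factor is optimal and is only $\exp O(\log^2 b)$, while the usual cell count gives $2^{b-1}$. For simple coverings of any genus and any degree at least~$3$, the sum of the Betti numbers equals $\mu$ up to a polynomial factor, and almost all the cohomology lies within $O(\log b)$ of the middle dimension.
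\end{abstract}

\section{Introduction}

\subsection{Preliminaries}

S.~Lando and D.~Zvonkine~\cite{LZ,Z} use cohomology classes on a compactified Hurwitz space to compute the degree of the Lyashko--Looijenga map on its strata. We go in the opposite direction and ask what this degree says about the cohomology of an open stratum. It turns out to control the size of the whole cohomology with almost no loss.

Let $\Conf_b$ be the space of $b$-element subsets of $\C$. Its fundamental group is the braid group $\Br_b$, with the standard generators $\sigma_1,\dots,\sigma_{b-1}$. Let $G$ be a finite group and $c\subset G$ a union of conjugacy classes. The braid group acts on $c^b$: the generator $\sigma_i$ replaces the entries $(x,y)$ in positions $i,i+1$ by $(xyx^{-1},x)$.

\begin{definition}
Let $X\subset c^b$ be a $\Br_b$-invariant subset. The {\em Hurwitz space} $\cH_X$ is the total space of the covering
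$$
LL:\cH_X\to\Conf_b
$$
with fiber $X$. We denote its degree by $\mu=|X|$.
\end{definition}

The space $\cH_X$ is a smooth affine variety of dimension $b$. Hence its cohomology vanishes above the middle dimension~$b$.

\begin{example}\label{Ex:strata}
Take $G=S_n$, and let $X$ consist of the transitive tuples with product~$1$ and with a given unordered list of nontrivial cycle types. Then $\cH_X$ parametrizes meromorphic functions with $n$ numbered simple poles and $b$ critical values of the given types. The degree $\mu$ is $n!$ times the usual Hurwitz number. In genus~$0$ these spaces are, up to adding a constant to the function, the open parts of the strata of~\cite{LZ,Z}.

If all the critical values are simple and the genus is $g$, we write $\cH_{g,n}$ and $\mu_{g,n}$. In this case $b=2g+2n-2$. The Hurwitz formula gives $\mu_{0,n}=(2n-2)!\,n^{n-3}$.
\end{example}

\subsection{The results}

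Denote by $\beta(b)$ the number of partitions of $b$ into powers of~$2$:
$$
\sum_{b\geq0}\beta(b)\,t^b=\prod_{j\geq0}\frac1{1-t^{2^j}}.
$$
Clearly $\beta(b)\leq(b+1)^{\log_2b}$. Throughout the paper $\K$ is an arbitrary field.

\begin{theorem}\label{Thm:universal}
Every Hurwitz space satisfies
$$
\dim H^*(\cH_X;\K)\leq\beta(b)\,\mu .
$$
More precisely, let $Q$ be a group of automorphisms of $G$ preserving~$X$. Then every simple $\K Q$-module occurs as a composition factor of $H^*(\cH_X;\K)$ at most $\beta(b)$ times as often as in the permutation module $\K[X]$.
\end{theorem}

The factor $\beta(b)$ cannot be lowered for any $b$. Indeed, if $X$ is a single point, then $\cH_X=\Conf_b$, and D.~Fuks~\cite{Fuks} showed that the mod~$2$ cohomology of this space has dimension exactly $\beta(b)$.

The second assertion of the theorem allows one to pass to quotients, and even to arbitrary finite coverings of $\Conf_b$.

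\begin{corollary}\label{Cor:index}
Every subgroup $\Gamma\subset\Br_b$ of finite index satisfies
$$
\dim H^*(\Gamma;\Q)\leq\beta(b)\,[\Br_b:\Gamma].
$$
In particular, the inequality of Theorem~\ref{Thm:universal} holds over $\Q$ for the strata with unnumbered poles, $\mu$ being replaced by the number of isomorphism classes of coverings.
\end{corollary}

For the classical Hurwitz spaces we find the size of the cohomology up to a polynomial factor, and we locate it. The estimates are uniform in the genus and in the degree.

\begin{theorem}\label{Thm:simple}
There are absolute constants $C,\eta>0$ such that, for all $g\geq0$, $n\geq3$ and $i\geq0$,
$$
\dim H^{b-i}(\cH_{g,n};\K)\leq b^C\,e^{-\eta i}\,\mu_{g,n}.
$$
On the other hand, as $b=2g+2n-2$ tends to infinity,
$$
\dim H^*(\cH_{g,n};\K)\geq(2-o(1))\,\frac{\mu_{g,n}}{b^2}.
$$
\end{theorem}

Comparing the two inequalities we obtain the following.

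\begin{corollary}
We have $\dim H^*(\cH_{g,n};\K)=b^{O(1)}\mu_{g,n}$. There is an absolute constant $C'$ such that, for large $b$, the degrees below $b-C'\log b$ account for a proportion at most $1/b$ of this dimension.
\end{corollary}

For instance, the Betti numbers of the space of generic rational functions of degree $n$ with numbered poles add up to $(2n-2)!\,n^{n+O(1)}$.

The same picture holds for the Hurwitz spaces used in arithmetic statistics, where the group is fixed.

\begin{theorem}\label{Thm:group}
Fix $G$ and $c$ with $|c|\geq2$. There are constants $C,\eta>0$ such that, for $X=c^b$ and all $b\geq2$, $i\geq0$,
$$
\dim H^{b-i}(\cH_X;\K)\leq b^C\,e^{-\eta i}\,|c|^b .
$$
If $b$ runs over the multiples of $|G|$, then $\dim H^*(\cH_X;\K)=b^{O(1)}|c|^b$.
\end{theorem}

We do not determine the exact power of $b$ in Theorems~\ref{Thm:simple} and~\ref{Thm:group}.

In Section~\ref{Sec:shuffle} we recall how the cohomology of $\cH_X$ is computed by the bar complex of a shuffle algebra. In Section~\ref{Sec:Lyndon} we split this algebra, and then its bar complex, into factors indexed by Lyndon words. Theorem~\ref{Thm:universal} follows in Section~\ref{Sec:universal}. Theorems~\ref{Thm:simple} and~\ref{Thm:group} are proved in Section~\ref{Sec:middle}.

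\subsection{Earlier work}

The cohomology of Hurwitz spaces has mostly been studied in low degrees. J.~Ellenberg, A.~Venkatesh and C.~Westerland~\cite{EVW} proved homological stability under a nonsplitting condition on $c$, and A.~Landesman and I.~Levy~\cite{LL} proved it in general. Outside the stable range one uses a cell decomposition of $\Conf_b$ with $2^{b-1}$ cells, which gives
$$
\dim H^k(\cH_X)\leq\binom{b-1}{k}\,\mu ;
$$
see~\cite{EVW} and the ``Complexity Theorem'' in the survey~\cite{RW}. We know of no earlier general bound without an exponential loss. This one is largest near $k=b/2$, where Theorems~\ref{Thm:simple} and~\ref{Thm:group} show that the cohomology is exponentially smaller than~$\mu$.

Our starting point is the description of the cohomology by quantum shuffle algebras due to Ellenberg, T.~Tran and Westerland~\cite{ETW}; see also M.~Kapranov and V.~Schechtman~\cite{KS}. The idea of splitting off the subalgebra generated in degree~$1$ appears in~\cite{ETW}. Factoring a Hopf algebra along Lyndon words is an idea of V.~Kharchenko~\cite{Kh}, extended by M.~Gra\~na and I.~Heckenberger~\cite{GH}. Lemma~\ref{Lem:factor} is a version of their result, which we prove in the form that we need. The proof of Lemma~\ref{Lem:Nichols} follows the method of D.~Anick~\cite{Anick}.

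\section{Hurwitz spaces and the shuffle algebra}
\label{Sec:shuffle}

\subsection{Spaces graded by braid orbits}

A particular set $X$ can be a tiny part of $c^b$, so we must keep track of braid orbits in all our constructions. Let $\Pi$ be the set of the orbits of $\Br_j$ on $c^j$, for all $j\geq0$. Concatenation makes it a monoid. An orbit $Y\subset c^j$ has {\em weight}~$j$. All its tuples have the same product $\pi(Y)\in G$. The group $\Aut(G,c)$ of the automorphisms preserving $c$ acts on $\Pi$, and it contains the inner automorphisms.

\begin{definition}
An {\em object} is a $\K$-vector space $M=\bigoplus_{Y\in\Pi}M_Y$ with finite-dimensional summands and with an action of $\Aut(G,c)$ such that $\phi(M_Y)=M_{\phi(Y)}$. For a union $X$ of orbits we put $M_X=\bigoplus_{Y\subset X}M_Y$.
\end{definition}

Objects form an abelian category with an exact tensor product. The map
$$
x\otimes y\mapsto\pi(Y)\cdot y\otimes x,\qquad x\in M_Y,\ y\in M',
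$$
is an isomorphism of objects $M\otimes M'\to M'\otimes M$, because the corresponding transformation of tuples is a braid. Thus the Grothendieck ring of the category is commutative. We allow infinite sums in this ring, provided they are finite in every weight. The class of $M$ is denoted by $[M]$.

We write $a\leq a'$ if $a'-a$ is the class of an object. Inequalities between classes of objects can be added and multiplied. If $[M]\leq[M']$, then $\dim M_X\leq\dim M'_X$ for every~$X$.

\subsection{The bar complex}

Let $V=\K[c]$, an object of weight~$1$, and put $v=[V]$. Then $V^{\otimes j}=\K[c^j]$. The {\em shuffle algebra} is
$$
A=\bigoplus_{j\geq0}A_j,\qquad A_j=V^{\otimes j},\qquad[A]=\frac1{1-v}.
$$
The product of $x\in A_i$ and $y\in A_j$ is the sum of the elements ${\rm sign}(w)\,\widetilde w(x\otimes y)$, where $w$ runs over the $(i,j)$-shuffles and $\widetilde w$ is the shortest positive braid that induces~$w$. For example, the multiplication $A_1\otimes A_{k-1}\to A_k$ is the operator
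\begin{equation}\label{Eq:T}
T_k=1-\sigma_1+\sigma_2\sigma_1-\dots+(-1)^{k-1}\sigma_{k-1}\cdots\sigma_1 .
\end{equation}

Cutting a tuple in two in all possible ways defines a coproduct $\Delta:A\to A\otimes A$, which makes $A$ a braided bialgebra~\cite{Rosso}. This means that $\Delta$ is multiplicative, if in the product of $A\otimes A$ the two middle factors are exchanged by the isomorphism above, taken with the sign $(-1)^{ij}$ on $A_i\otimes A_j$.

For a graded algebra $R=\K\oplus R^+$ we write $\Tor^R_i$ for $\Tor^R_i(\K,\K)$, and $\Tor^R$ for the sum over all~$i$. This is the homology of the {\em bar complex}. Its $i$th term $(R^+)^{\otimes i}$ is spanned by the symbols $[x_1|\dots|x_i]$, and its differential is the alternating sum of the ways to erase a bar and multiply.

\begin{proposition}[\cite{ETW}]\label{Prop:ETW}
There is an isomorphism
$$
H^{b-i}(\cH_X;\K)\simeq(\Tor^A_i)_X ,
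$$
compatible with the automorphisms of $(G,c)$ that preserve~$X$.
\end{proposition}

Let us recall the reason. Following Fox, Neuwirth and Fuks, group the points of a configuration into columns according to their real parts. The configurations with columns of sizes $\alpha_1,\dots,\alpha_i$ form an open cell of dimension $b+i$. Its lifts to $\cH_X$ form a basis of $(A_{\alpha_1}\otimes\dots\otimes A_{\alpha_i})_X$. On the boundary two neighboring columns merge, and their points are shuffled. So, with suitable orientations, the $X$-part of the bar complex computes the Borel--Moore homology of $\cH_X$. It remains to apply Poincar\'e duality.

We will also use a classical fact about algebras generated in a single degree.

\begin{lemma}\label{Lem:onedegree}
Let $R=\bigoplus_{m\geq0}R_m$, with $R_0=\K$, be a graded algebra in the category of objects, generated by $U=R_1$. Denote by $\Tor^R(m)$ the part of degree $m$ in $\Tor^R$. Then
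$$
[\Tor^R(m)]\leq[U]^m,
$$
and only the homological degrees $i\leq m$ occur in $\Tor^R(m)$.
\end{lemma}

\paragraph{Proof.} Let $J$ be the augmentation ideal of the tensor algebra of $U$, and $I\subset J^2$ the ideal of relations. Govorov's formulas (\cite{Gov}, see also~\cite{BK}) read
$$
\Tor^R_{2p+1}=\frac{JI^p\cap I^pJ}{I^{p+1}+JI^pJ},\qquad
\Tor^R_{2p+2}=\frac{I^{p+1}\cap JI^pJ}{JI^{p+1}+I^{p+1}J},\qquad p\geq0.
$$
For every $i$, the numerator of $\Tor^R_{i+1}$ is contained in the denominator of $\Tor^R_i$. So all these spaces are different quotients of one filtration of the tensor algebra. This proves the inequality. The last assertion is clear from the bar complex. \qed

\section{Splitting the shuffle algebra along Lyndon words}
\label{Sec:Lyndon}

The algebra $A$ has generators in many weights, so Lemma~\ref{Lem:onedegree} does not apply to it. Here we cut it into algebras to which the lemma does apply.

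\subsection{Words}

A {\em word} is a finite sequence $\alpha=(\alpha_1,\dots,\alpha_r)$ of positive integers. It has {\em length} $r$ and {\em weight} $|\alpha|=\sum\alpha_i$. Denote the dictionary order by~$<$. A nonempty word is a {\em Lyndon word} if it is smaller than each of its proper nonempty suffixes. We need three standard facts; see~\cite{Reut}, Chapters 5 and~6.

\begin{enumerate}
\item Every word can be written uniquely as $\ell_1^{m_1}\dots\ell_s^{m_s}$, where $\ell_1>\dots>\ell_s$ are Lyndon words. They are called its {\em Lyndon factors}.

\item If $\ell<\ell'$ are Lyndon words, then $\ell\ell'$ is a Lyndon word.

\item (Radford's theorem.) The shuffle product of $m_1$ copies of $\ell_1$, \dots, $m_s$ copies of $\ell_s$, divided by $m_1!\cdots m_s!$, equals $\ell_1^{m_1}\dots\ell_s^{m_s}$ plus a nonnegative combination of smaller words.
\end{enumerate}

Let us say that $\alpha$ {\em dominates} $\gamma$ if every Lyndon factor of $\alpha$ is greater than every Lyndon factor of~$\gamma$. Applying the third fact to $\alpha$, $\gamma$ and $\alpha\gamma$, we see that in this case every way of shuffling $\alpha$ with $\gamma$, other than the concatenation, gives a word smaller than $\alpha\gamma$.

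On the words of a given weight we introduce a second total order. We write $\alpha\succ\alpha'$ if $\alpha$ is longer than $\alpha'$, or if they have the same length and $\alpha>\alpha'$. This relation is preserved by concatenation with any word, on either side.

\subsection{Factoring the algebra}

For a word $\alpha$, let $A(\alpha)\subset A_{|\alpha|}$ be the span of the products $x_1\cdots x_r$ with $x_i\in A_{\alpha_i}$. Put
$$
F_\alpha=\sum_{\alpha'\succeq\alpha}A(\alpha'),\qquad
F^+_\alpha=\sum_{\alpha'\succ\alpha}A(\alpha'),\qquad
E_\alpha=F_\alpha/F^+_\alpha .
$$
These are objects. The $F_\alpha$ form a multiplicative filtration of $A$, whose associated graded algebra is $E=\bigoplus E_\alpha$. The multiplication maps $E_\alpha\otimes E_\gamma\to E_{\alpha\gamma}$ are surjective.

\begin{lemma}\label{Lem:factor}
If $\alpha$ dominates $\gamma$, then $E_\alpha\otimes E_\gamma\to E_{\alpha\gamma}$ is an isomorphism.
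\end{lemma}

\paragraph{Proof.} Consider the map induced by the coproduct,
$$
D:A_{|\alpha|+|\gamma|}\to(A_{|\alpha|}/F^+_\alpha)\otimes(A_{|\gamma|}/F^+_\gamma).
$$
Take a word $\omega=(\omega_1,\dots,\omega_r)\succeq\alpha\gamma$ and elements $x_i\in A_{\omega_i}$. Since $\Delta$ is multiplicative, $\Delta(x_1\cdots x_r)$ is a sum of terms indexed by the splittings $\omega_i=\omega_i'+\omega_i''$. Such a term lies in $A(\alpha')\otimes A(\gamma')$, where $\alpha'$ and $\gamma'$ are the sequences $(\omega'_i)$ and $(\omega''_i)$ with the zeros erased.

Suppose that the term contributes to $D$. Then $\alpha'\preceq\alpha$ and $\gamma'\preceq\gamma$. The lengths of $\alpha'$ and $\gamma'$ add up to at least $r$, while those of $\alpha$ and $\gamma$ add up to at most~$r$. Hence $\alpha'$ is as long as $\alpha$, $\gamma'$ is as long as $\gamma$, and no letter of $\omega$ is split into two positive parts. In other words, $\omega$ is a shuffle of $\alpha'$ and~$\gamma'$.

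Apply the same shuffle to $\alpha$ and $\gamma$, and call the result $\widehat\omega$. Then $\widehat\omega\geq\omega$, with equality only if $\alpha'=\alpha$ and $\gamma'=\gamma$. We obtain
$$
\alpha\gamma\geq\widehat\omega\geq\omega\geq\alpha\gamma .
$$
So $\omega=\alpha\gamma$, and the shuffle is the concatenation.

It follows that $D$ vanishes on $F^+_{\alpha\gamma}$, and that $D(xy)$ is the class of $x\otimes y$ for $x\in A(\alpha)$, $y\in A(\gamma)$. Thus the composition of our multiplication map with $D$ is the natural inclusion of $E_\alpha\otimes E_\gamma$. This proves injectivity. \qed

\bigskip

For a Lyndon word $\ell$ put
$$
B_\ell=\bigoplus_{m\geq0}E_{\ell^m},\qquad e_\ell=[E_\ell].
$$
The algebra $B_\ell$ is graded by $m$ and generated by $E_\ell$. In all the products below, $\ell$ runs over the Lyndon words. There are finitely many of them in each weight.

\begin{corollary}\label{Cor:PBW}
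We have $[A]=\prod_\ell[B_\ell]$. In particular,
$$
\prod_\ell(1+e_\ell)\leq\frac1{1-v}.
$$
\end{corollary}

\subsection{Factoring the bar complex}

\begin{proposition}\label{Prop:Tor}
In every homological degree,
$$
[\Tor^A]\leq\prod_\ell\,[\Tor^{B_\ell}].
$$
\end{proposition}

\paragraph{Proof.} If a complex has a filtration that is finite in each weight, then the class of its homology is at most that of the homology of the associated graded complex. We use this twice.

First, the filtration $F$ allows us to replace the bar complex of $A$ by that of~$E$. The latter is the sum of the spaces $E_{\alpha^1}\otimes\dots\otimes E_{\alpha^i}$ over all lists of nonempty words. To such a summand we assign the sequence
$$
L=(\ell_1,\dots,\ell_N)
$$
obtained by writing down the Lyndon factors of $\alpha^1$, then those of $\alpha^2$, and so on, with repetitions. The bars stand in some of the gaps of this sequence. Erasing a bar between $\ell_j\geq\ell_{j+1}$ does not change~$L$. Erasing a bar between $\ell_j<\ell_{j+1}$ decreases $N$, by the second fact on Lyndon words.

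Now filter the complex by~$N$. The associated graded complex is a direct sum of complexes $K_L$, one for each sequence~$L$. In $K_L$, every gap with $\ell_j<\ell_{j+1}$ carries a bar, which the differential never erases.

Suppose that $\ell_j>\ell_{j+1}$ for some~$j$. The summands without a bar in this gap form a subcomplex of $K_L$. By Lemma~\ref{Lem:factor}, erasing this bar maps the other summands isomorphically onto the subcomplex. So $K_L$ is the cone of an isomorphism, and it is acyclic.

There remain the nondecreasing sequences. Such a sequence is determined by the multiplicities $m_\ell$ of the Lyndon words in it. Its runs of equal words are separated by permanent bars. Therefore $K_L$ is the tensor product, over all $\ell$, of the parts of degree $m_\ell$ of the bar complexes of the algebras $B_\ell$. The K\"unneth formula completes the proof. \qed

\section{Proof of the universal bound}
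\label{Sec:universal}

\paragraph{Proof of Theorem~\ref{Thm:universal}.}
We may take $c=G$. By Proposition~\ref{Prop:Tor} and Lemma~\ref{Lem:onedegree},
$$
[\Tor^A]\leq\prod_\ell\frac1{1-e_\ell}=\prod_{j\geq0}\ \prod_\ell\,\bigl(1+e_\ell^{2^j}\bigr).
$$
Fix $j$. Denote by $p_s$ the part of weight $s$ of $\prod_\ell(1+e_\ell)$. Corollary~\ref{Cor:PBW} says that $p_s\leq v^s$. In particular $e_\ell\leq v^{|\ell|}$. We apply the last inequality to all the factors of $e_\ell^{2^j}$ but one:
$$
\prod_\ell\bigl(1+e_\ell^{2^j}\bigr)
\leq\prod_\ell\bigl(1+e_\ell\,v^{(2^j-1)|\ell|}\bigr)
=\sum_{s\geq0}p_s\,v^{(2^j-1)s}
\leq\frac1{1-v^{2^j}}.
$$
Multiplying over all $j$, we get
$$
[\Tor^A]\leq\sum_{b\geq0}\beta(b)\,v^b .
$$
The functor $M\mapsto M_X$ from objects to $\K Q$-modules is exact. It takes $V^{\otimes b}$ to $\K[X]$ and, by Proposition~\ref{Prop:ETW}, it takes $\Tor^A$ to $H^*(\cH_X;\K)$. \qed

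\paragraph{Proof of Corollary~\ref{Cor:index}.}
The braid group acts on the free group $\Phi$ with generators $x_1,\dots,x_b$. This action has the congruence subgroup property (\cite{DDH,Asada}, see also~\cite{McR}): there is a characteristic subgroup $\Phi_0\subset\Phi$ of finite index such that $\Gamma$ contains the kernel of $\Br_b\to\Aut(\Phi/\Phi_0)$.

Let $G=\Phi/\Phi_0$, let $Q\subset\Aut(G)$ be the image of $\Br_b$, and let $X$ be the braid orbit of $(x_1,\dots,x_b)\in G^b$. The group $Q$ acts on $X$ simply transitively, by applying an automorphism to all the entries. So $\cH_X\to\Conf_b$ is a Galois covering with group~$Q$. The covering that corresponds to $\Gamma$ is $\cH_X/Q'$ for a subgroup $Q'\subset Q$ of index $[\Br_b:\Gamma]$, and it is a classifying space of~$\Gamma$. Hence
$$
\dim H^*(\Gamma;\Q)=\dim H^*(\cH_X;\Q)^{Q'}\leq\beta(b)\dim\Q[X]^{Q'}=\beta(b)\,[\Br_b:\Gamma].
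$$
For the last assertion, apply this to each connected component of the stratum. \qed

\section{Concentration near the middle dimension}
\label{Sec:middle}

By Proposition~\ref{Prop:Tor}, a class of degree $b-i$ requires at least $i$ Lyndon factors. Corollary~\ref{Cor:PBW} makes it expensive to have many distinct factors. We will now show that repeated factors are expensive as well.

\subsection{Two local estimates}

\begin{definition}
Let $M$ be an object of weight~$k$. A nonnegative function $\varphi$ on $c^k$ is a {\em majorant} of $M$ if $\dim M_Y\leq\sum_{y\in Y}\varphi(y)$ for every orbit~$Y$. It is {\em exact} if equality always holds.
\end{definition}

Every object of weight $k$ has an exact majorant, constant on orbits. Let $M_1,\dots,M_r$ have weights adding up to $b$ and majorants $\varphi_1,\dots,\varphi_r$. Cut each $x\in X$ into consecutive blocks $x^1,\dots,x^r$ whose lengths are these weights. Since $X$ is a disjoint union of products of orbits $Y_1\times\dots\times Y_r$, we have
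\begin{equation}\label{Eq:majorant}
\dim(M_1\otimes\dots\otimes M_r)_X\leq\sum_{x\in X}\varphi_1(x^1)\cdots\varphi_r(x^r),
\end{equation}
with equality for exact majorants.

The one-letter word $1$ plays a special role. As $1^m$ is the greatest word of weight $m$ for $\succ$, the algebra $B=B_1$ is the subalgebra of $A$ generated by~$V$.

\begin{lemma}\label{Lem:repeat}
For every Lyndon word $\ell\neq1$, the function equal to $1$ if $y_1=y_2$ and to $7/8$ otherwise is a majorant of $E_\ell$.
\end{lemma}

\paragraph{Proof.} Let $k=|\ell|\geq2$. We first compare $E_\ell$ with the cokernel of the operator~(\ref{Eq:T}), by the argument of Milnor and Moore~\cite{MM}.

Put $W=A/B^+A$, so that $W_k$ is the cokernel of $T_k$. Choose a $\Pi$-graded section $w\mapsto\widetilde w$ of $A\to W$. The map $B\otimes W\to A$, $x\otimes w\mapsto x\widetilde w$, is surjective by induction on the weight. Let $\psi:A\to A\otimes W$ be induced by~$\Delta$. For $x\in B$ we have $\Delta(x)\in x\otimes1+B\otimes B^+$. Hence $\psi(x\widetilde w)=(x\otimes1)\,\psi(\widetilde w)$, which is $x\otimes w$ plus terms of smaller weight in the second factor. So our map is also injective.

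Thus $B\otimes W$ and $B\otimes\bigotimes_{\ell'\neq1}B_{\ell'}$ have the same $\Pi$-graded dimension, namely that of~$A$. The graded dimension of $B$ has constant term~$1$ and can be cancelled. Therefore $\dim(E_\ell)_Y\leq\dim W_Y$ for every orbit $Y\subset c^k$.

Let $\nu$ be the number of tuples in $Y$ with $y_1\neq y_2$, that is, of those moved by $\sigma_1$. It remains to show that $T_k$ has rank at least $\nu/8$ on $\K[Y]$. For $k=2$ the rank is $|Y|-1\geq\nu/2$.

Let $k\geq3$, $s=\sigma_{k-2}$, $t=\sigma_{k-1}$. All the terms of $T_k$ except the last two commute with $t$, and
$$
T_kt-tT_k=\pm Z\,\sigma_{k-3}\cdots\sigma_1,\qquad Z=st-ts-tst+t^2s .
$$
So the rank of $Z$ is at most twice that of $T_k$. Since $t$ is conjugate to $\sigma_1$, there are $\nu$ tuples $y\in Y$ with $ty\neq y$. We claim that $Zy\neq0$ for each of them.

Let the last three entries of $y$ be $(p,q,r)$, with $q\neq r$. The last two entries of $sty$ are $(p,q)$, and those of $tsy$ are $(prp^{-1},p)$. Hence $tsy\neq sty$. Also $tsy\neq tsty$, because $ty\neq y$. If $p\neq r$, then $tsy\neq t^2sy$, and the tuple $tsy$ occurs in $Zy$ with coefficient~$-1$. If $p=r$, then $Zy=sty-stsy$, which is nonzero since $p\neq q$. This proves the claim.

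Each row of the matrix $Z$ has at most four nonzero entries, and a basis of rows must meet every nonzero column. So the rank of $Z$ is at least $\nu/4$. \qed

\bigskip

To treat the word $1$, fix a total order on~$c$. Call a pair in $c^2$ {\em maximal} if it is lexicographically the greatest in its $\Br_2$-orbit. A pair $(p,p)$ is maximal. A pair $(p,q)$ with $p<q$ is not, since $\sigma_1^{-1}(p,q)$ begins with~$q$.

\begin{definition}
A {\em window} is a set of four consecutive positions. A quadruple $(p,q,r,s)$ is {\em good} if $(p,q)$ and $(r,s)$ are maximal and $(q,r)$ is not.
\end{definition}

\begin{lemma}\label{Lem:Nichols}
The function on $c^m$ that equals $0$ if some window contains a good quadruple, and $1$ otherwise, is a majorant of $\Tor^B(m)$.
\end{lemma}

\paragraph{Proof.} Write $B$ as a quotient of the tensor algebra of~$V$. Let $B'$ be the quotient by the lexicographically leading monomials of all the relations. It is the associated graded algebra of a filtration of $B$ compatible with the $\Pi$-grading. So it suffices to bound the $\Pi$-graded dimension of $\Tor^{B'}(m)$.

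The bar complex of $B'$ splits according to the monomials $y\in c^m$. The homology of each summand has dimension at most~$1$, by the formulas in the proof of Lemma~\ref{Lem:onedegree}.

The quadratic relations of $B$ form the kernel of $1-\sigma_1$, which is spanned by the sums over the orbits. Hence a product of two letters vanishes in $B'$ exactly when the pair is maximal. Suppose that $y$ contains a good quadruple $(p,q,r,s)$. Then the summand of $y$ has permanent bars between $p$ and $q$ and between $r$ and~$s$. It has the acyclic complex $[q|r]\mapsto[qr]$ as a tensor factor, so it is acyclic. \qed

\subsection{Summing over the Lyndon factors}

\begin{definition}
A $\Br_b$-invariant set $X$ is {\em $\varepsilon$-flexible} if the following holds. Choose a window and fix all the entries outside it. Then, among the tuples of $X$ with these entries, a proportion at least $\varepsilon$ have a good quadruple in the window.
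\end{definition}

The middle entries of a good quadruple are distinct. Moreover, the possible contents of the window form a $\Br_4$-invariant set, on which $\sigma_1$ and $\sigma_2$ move equally many elements. So in a flexible set the first two entries of the window are also distinct in a proportion at least $\varepsilon$ of the cases.

\begin{proposition}\label{Prop:flexible}
For every $\varepsilon>0$ there are $C>0$ and $z>1$ such that every $\varepsilon$-flexible set $X$ with $b\geq2$ satisfies
$$
\sum_iz^i\dim H^{b-i}(\cH_X;\K)\leq b^C\mu .
$$
The constants do not depend on $G$, $c$ or $\K$.
\end{proposition}

\paragraph{Proof.} Put $\rho=1-\varepsilon/8$ and $z=\rho^{-1/8}$. By Propositions~\ref{Prop:ETW} and~\ref{Prop:Tor} and Lemma~\ref{Lem:onedegree}, the left-hand side is at most
\begin{equation}\label{Eq:sum}
\sum_{(m_\ell)}z^{\sum m_\ell}\,
\dim\Bigl(\Tor^B(m_1)\otimes\bigotimes_{\ell\neq1}E_\ell^{\otimes m_\ell}\Bigr)_X ,
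\end{equation}
where $\sum m_\ell|\ell|=b$. For a given term put
$$
S=\{\ell\neq1:\ m_\ell>0\},\qquad r=\sum_{\ell\in S}(m_\ell-1),\qquad
s=\sum_{\ell\in S}|\ell|,
$$
$$
N(S)=\dim\Bigl(\bigotimes_{\ell\in S}E_\ell\otimes V^{\otimes(b-s)}\Bigr)_X .
$$

We are free to reorder the tensor factors. We place first one copy of each $E_\ell$, $\ell\in S$, then the $r$ remaining copies, then $\Tor^B(m_1)$. Now we apply~(\ref{Eq:majorant}). For the first copies we use exact majorants.

We divide the remaining copies into $\lfloor r/2\rfloor$ consecutive pairs. For the first block of each pair we use Lemma~\ref{Lem:repeat}, and for the other blocks the majorant~$1$. Every block has length at least~$2$, so each pair contains the window that starts at its first position. In the last block we choose $\lfloor m_1/4\rfloor$ disjoint windows and apply Lemma~\ref{Lem:Nichols} to these windows only.

We have obtained at least $(r+m_1)/4-2$ disjoint windows, all situated after the first $s$ positions. Each of them carries a factor that depends only on its own entries. By flexibility, the mean of this factor is at most $\rho$ whenever the entries outside the window are fixed. Averaging over the windows one after another, we bound the dimension in~(\ref{Eq:sum}) by $\rho^{(r+m_1)/4-2}N(S)$.

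Since $\sum m_\ell=|S|+r+m_1$, the whole term is at most $\rho^{-2}z^{|S|-r-m_1}N(S)$. Choose an integer $a\geq z/(1-z^{-1})$. Summing the geometric series in the multiplicities, we see that~(\ref{Eq:sum}) is at most
$$
\rho^{-2}\,a\sum_Sa^{|S|}N(S),
$$
where the sum is over the sets $S$ with $s\leq b$. Finally, by Corollary~\ref{Cor:PBW},
$$
\sum_Sa^{|S|}\prod_{\ell\in S}e_\ell\leq\prod_\ell(1+ae_\ell)\leq\prod_\ell(1+e_\ell)^a\leq\frac1{(1-v)^a}.
$$
Multiply the part of weight $s$ by $v^{b-s}$, take the dimension of the $X$-part, and sum over $s\leq b$. This gives $\sum_Sa^{|S|}N(S)\leq\binom{b+a}{a}\mu$. \qed

\begin{example}
Let $X$ be the set of all orderings of $b$ distinct commuting elements. It is $5/24$-flexible, and $\cH_X$ is the space of ordered configurations. The dimension of $H^{b-i}(\cH_X)$ is the number of permutations of $b$ elements with $i$ cycles, so the typical value of $i$ is close to $\log b$. Thus the logarithmic width given by Proposition~\ref{Prop:flexible} is of the right order.
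\end{example}

\subsection{The lower bound}

The Euler characteristic of $\cH_X$ vanishes, so we use that of its quotient by the affine group.

\begin{proposition}\label{Prop:lower}
Suppose that $b\geq3$ and that all the tuples of $X$ have product~$1$. Then
$$
\dim H^*(\cH_X;\K)\geq\frac{2\mu}{b^2}-8\,|c|^{b/2}.
$$
\end{proposition}

\paragraph{Proof.} By the universal coefficient theorem we may take $\K=\Q$. The space $\cH_X$ parametrizes $G$-coverings of $\CP^1$, unramified over $\infty$, with a marked point over~$\infty$. So the affine group of $\C$ acts on it.

Let $P\subset\Conf_b$ be the set of configurations with sum~$0$ and discriminant~$1$, and let $P_X\subset\cH_X$ be its preimage. The discriminant is homogeneous of degree $N=b(b-1)$. If $U$ is the group of the $N$th roots of unity, then $\cH_X=\C\times(\C^*\times P_X)/U$. Hence $H^*(\cH_X)=H^*(\C^*)\otimes H^*(P_X)^U$, and
$$
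\dim H^*(\cH_X)\geq2\,|\chi(P_X/U)|=\frac2N\,\Bigl|\sum_{\zeta\in U}\chi(P_X^\zeta)\Bigr| .
$$
Ordering the points turns $P$ into an $N$-sheeted covering of $\cM_{0,b+1}$, whose Euler characteristic is $\pm(b-2)!$. Thus $\chi(P)=\pm1$, and the term $\zeta=1$ equals~$\pm\mu$.

Let $\zeta$ have order $d\geq2$. The set $P^\zeta$ is empty unless $d$ divides $b$ or $b-1$, which leaves fewer than $2b$ values of~$\zeta$. A configuration in $P^\zeta$ consists of $m=\lfloor b/d\rfloor$ regular polygons and possibly the origin. Ordering the polygons turns $P^\zeta$ into an $(N/d)$-sheeted covering of $\cM_{0,m+2}$. Thus $|\chi(P^\zeta)|=N/(dm)\leq b$. The group $U$ permutes the connected components of $P^\zeta$ transitively, so they all have the same Euler characteristic.

Over each component, $P_X^\zeta$ is a covering of degree at most $|c|^m$. To see this, take a configuration whose nonzero points have distinct arguments, and join these points to $\infty$ by rays. A marked $G$-covering is determined by its monodromies along the rays. If it is fixed by $\zeta$, the rays issued from one polygon have equal monodromies.

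So the terms $\zeta\neq1$ add up to at most $2b^2|c|^{b/2}$ in absolute value, and the proposition follows. \qed

\subsection{Proofs of Theorems~\ref{Thm:simple} and~\ref{Thm:group}}

\paragraph{Proof of Theorem~\ref{Thm:simple}.}
Here $c$ is the set of transpositions in $S_n$, and $X$ is the set of transitive tuples with product~$1$. For the upper bound it suffices to show that $X$ is $\varepsilon$-flexible with an absolute constant~$\varepsilon$.

Fix the entries outside a window. If the window can be filled by a constant quadruple $(p,p,p,p)$, it can also be filled by $(p,p,q,q)$ for any transposition~$q$. As $n\geq3$, at most one third of the possible quadruples are constant. A $\Br_4$-orbit has at most $10^4$ elements, since a group generated by four transpositions contains at most ten transpositions. So we may take $\varepsilon=\frac23\cdot10^{-4}$, once we know that every orbit of nonconstant quadruples contains a good one.

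Let $r$ be the greatest transposition that occurs in such an orbit. A braid can carry an entry unchanged to any position, so the orbit contains a quadruple $(p,q,r,s)$. The pairs in a $\Br_2$-orbit of transpositions have distinct first entries, and therefore $(r,s)$ is maximal. Applying a power of $\sigma_1$, we make $(p,q)$ maximal as well; in particular $p\geq q$. If $q\neq r$, then $q<r$ and the quadruple is good. If $q=r$, the quadruple is $(r,r,r,s)$ with $s<r$. Carrying the first two entries to the right, we obtain the good quadruple $(r,s,r,r)$.

For the lower bound we use Proposition~\ref{Prop:lower}. We must check that $|c|^{b/2}=|c|^{n-1+g}$ is $o(\mu_{g,n}/b^2)$. A tuple of genus $0$ can be followed by any $2g$ transpositions with product~$1$. The number of the latter is $\sum_{\tau\in S_n}f(\tau)^2$, where $f(\tau)$ counts the $g$-tuples with product~$\tau$. This sum is at least $|c|^g$, and also at least $|c|^{2g}/n!$ by the Cauchy--Schwarz inequality. By the Hurwitz formula,
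$$
\frac{\mu_{0,n}}{n!\,|c|^{n-1}}=\frac{2^{n-1}}{n^3}\cdot\frac{(2n-2)!}{(n-1)!\,(n-1)^{n-1}}\geq\frac18 .
$$
Consequently $\mu_{g,n}/|c|^{b/2}\geq\frac18\max(n!,3^g)$, which grows at least exponentially with~$b$. \qed

\paragraph{Proof of Theorem~\ref{Thm:group}.}
If $q<r$ are two elements of $c$, the quadruple $(q,q,r,r)$ is good. So $c^b$ is $|c|^{-4}$-flexible, and Proposition~\ref{Prop:flexible} gives the upper bound.

A product of $|G|$ independent uniform elements of $c$ equals $1$ with positive probability. Hence the random walk on $G$ with such steps converges to the uniform distribution on a subgroup. So, when $b$ is a large multiple of $|G|$, at least $|c|^b/(2|G|)$ tuples have product~$1$. They define a union of components of $\cH_X$, to which we apply Proposition~\ref{Prop:lower}. \qed

\begin{remark}
The proof of flexibility in Theorem~\ref{Thm:simple} applies without change to the transitive factorizations of any given permutation into $b$ transpositions. So the upper bound of that theorem also holds with an arbitrary ramification over~$\infty$. This includes the spaces of polynomials of degree $n$ with $n-1$ distinct critical values, for which $\mu=n^{n-2}$.
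\end{remark}

\end{document}
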